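\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\jac}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator*{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Fourth moments of quadratic Dirichlet $L$-functions along linear forms and shifted convolution sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

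\begin{document}

\begin{abstract}
We sum the product of four central values $L(1/2,\chi_{8d})$, with $d$ running over the values of four pairwise non-proportional binary linear forms, and obtain the full main term with a power saving in the error. Four-term arithmetic progressions are a special case. The proof shows that $d\mapsto L(1/2,\chi_{8d})$ differs from a short Dirichlet polynomial by a function whose Gowers $U^3$ norm is smaller than the trivial bound by a power. As a consequence we also evaluate, for almost all shifts $h$, the triple correlation of the central values at $d$, $d+h$ and $d+2h$. All results are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

This paper is concerned with correlations between central values of quadratic Dirichlet $L$-functions whose discriminants satisfy linear relations. We first fix the family, and the norms in which errors will be measured.

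\subsection{The family and the Gowers norms}\label{ss:notation}
For odd square-free $d>0$, the Kronecker symbol $\chi_{8d}=\jac{8d}{\cdot}$ is an even primitive character of conductor $8d$. For any integer $d\geq 1$ put
\begin{equation}
\cL(d)=\mu^2(2d)\,L(1/2,\chi_{8d}).
\end{equation}
We write $e(x)=e^{2\pi ix}$ and $\widehat w(\xi)=\int_\R w(x)e(-x\xi)\,dx$. The symbol $\sum^\flat$ denotes a sum over odd square-free positive integers, and $\E$ denotes an average.

For a finitely supported $f\colon\Z\to\C$, let $\|f\|_p$ be its $\ell^p$ norm and let $\Delta_kf(d)=f(d+k)\overline{f(d)}$. The Gowers norms \cite{Gow01} are given by
\begin{equation}\label{e:gowers}
\|f\|_{U^2}^4=\int_0^1\Big|\sum_d f(d)e(d\xi)\Big|^4d\xi,
\qquad
\|f\|_{U^3}^8=\sum_{k\in\Z}\|\Delta_kf\|_{U^2}^4 .
\end{equation}
They satisfy the triangle inequality, and they do not change when $f(d)$ is multiplied by $e(d\xi)$. We leave them unnormalized, so the trivial bound for a bounded function on an interval of length $X$ is $\|f\|_{U^3}\ll X^{1/2}$.

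Throughout, $X$ is large and $\epsilon>0$ is small. In exponents, $\epsilon$ may grow by a bounded factor from one occurrence to the next. Implied constants may depend on $\epsilon$, and on the smooth weights and linear forms that have been fixed.

\subsection{The object of study: Moments along linear forms}\label{ss:object}
Let $\psi=(\psi_1,\dots,\psi_t)$ be affine-linear forms in $s$ variables with integer coefficients. Let $W\in C_c^\infty(\R^s)$ be such that every $\psi_i$ is positive on the support of $W(\cdot/X)$. We study
\begin{equation}\label{e:S}
S_\psi(X)=\sum_{x\in\Z^s}W(x/X)\prod_{i=1}^t\cL(\psi_i(x)).
\end{equation}

To describe the main term, put
\begin{equation}\label{e:K}
K(z)=\frac2z\Big(\frac8\pi\Big)^{z/2}\frac{\Gamma(\frac14+\frac z2)}{\Gamma(\frac14)}\,(1-2^{-1-2z})\,\zeta(1+2z).
\end{equation}
In $\Re(z)>-\frac12$ its only pole is at $z=0$, where $K(z)\sim 1/(2z^2)$, and it decays exponentially in vertical strips. Let $\rho_{z,2}(d)=\one_{2\nmid d}$. For odd primes $p$ let
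\begin{equation}\label{e:rho}
\rho_{z,p}(d)=\begin{cases}1&\text{if }p\nmid d,\\ 1-p^{-1-2z}&\text{if }p\,\|\,d,\\ 0&\text{if }p^2\mid d,\end{cases}
\qquad\text{and put}\qquad \rho_z(d)=\prod_p\rho_{z,p}(d).
\end{equation}
For $\bz=(z_1,\dots,z_t)$ define
\begin{align}
Z_\psi(\bz)&=\prod_p\ \E_{x\in(\Z/p^2\Z)^s}\ \prod_{i=1}^t\rho_{z_i,p}(\psi_i(x))\Big(1+\jac{8\psi_i(x)}{p}p^{-\frac12-z_i}\Big),\label{e:Z}\\
I_\psi(\bz)&=\int_{\R^s}W(x/X)\prod_{i=1}^t\psi_i(x)^{z_i/2}\,dx.
\end{align}
For the systems considered below, $Z_\psi$ is holomorphic near $\bz=0$, as shown in \S\ref{ss:euler}. The main term is
\begin{equation}\label{e:M}
\cM_\psi(X)=\Res_{z_1=0}\cdots\Res_{z_t=0}\ Z_\psi(\bz)\,I_\psi(\bz)\prod_{i=1}^tK(z_i).
\end{equation}

\subsection{Statement of results in the case of arithmetic progressions}

\begin{theorem}\label{thm:AP}
Fix $W\in C_c^\infty((0,\infty)^2)$. There is a polynomial $P$ of degree at most $4$ such that
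\begin{equation}
\sum_{d,h}W\Big(\frac dX,\frac hX\Big)\cL(d)\cL(d+h)\cL(d+2h)\cL(d+3h)=X^2P(\log X)+O\big(X^{2-\frac1{5600}+\epsilon}\big).
\end{equation}
The coefficient of $(\log X)^4$ is $c\iint W$, for an absolute constant $c>0$.
\end{theorem}

\begin{remark}
Each $\cL(d)$ is essentially a sum of characters to moduli up to $X^{1/2}$. The product of four such moduli reaches $X^2$, which is the number of pairs $(d,h)$. Four is therefore the first number of factors for which Poisson summation, followed by a trivial estimate of the dual sum, saves nothing. We have not tried to optimize the exponent $1/5600$.
\end{remark}

\subsection{Separating the small moduli from the large moduli}
Fix a smooth function $V_0\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $Y\geq1$ define
\begin{equation}\label{e:model}
\cL_Y(d)=\frac1{2\pi i}\int_{(1)}K(z)\,d^{z/2}\rho_z(d)\sumflat_m\jac{8d}{m}\frac{V_0(m/Y)}{m^{\frac12+z}}\,dz .
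\end{equation}
Without the cutoff $V_0$ the right side would equal $\cL(d)$. The next theorem says that the discarded terms are uniform in the sense of Gowers. The other results are deduced from it.

\begin{theorem}\label{thm:U3}
Fix $\Omega\in C_c^\infty(0,\infty)$. For $1\leq Y\leq X^{1/140}$,
\begin{equation}\label{e:U3}
\big\|\Omega(\cdot/X)\,(\cL-\cL_Y)\big\|_{U^3}\ll X^{\frac12+\epsilon}\,Y^{-\frac1{40}} .
\end{equation}
Moreover $\Omega(\cdot/X)\cL$ and $\Omega(\cdot/X)\cL_Y$ have $\ell^2$ norm $O(X^{1/2+\epsilon})$.
\end{theorem}

\subsection{Statement of the main result for general linear forms}

\begin{theorem}\label{thm:general}
Let $\ell=(\ell_1,\dots,\ell_4)$ be pairwise non-proportional linear forms in $\Z[x_1,x_2]$. Let $W\in C_c^\infty(\R^2)$ be supported where all the $\ell_i$ are positive. Then
\begin{equation}
S_\ell(X)=\cM_\ell(X)+O\big(X^{2-\frac1{5600}+\epsilon}\big).
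\end{equation}
Here $\cM_\ell(X)=X^2P(\log X)$ for a polynomial $P$ of degree at most $4$, and the coefficient of $(\log X)^4$ is $2^{-8}Z_\ell(0)\iint W$. We have $Z_\ell(0)>0$ unless $2$ always divides one of the $\ell_i(x)$, or the square of some fixed odd prime always does.
\end{theorem}

\subsection{Applications}
Theorem~\ref{thm:U3} controls one factor in \eqref{e:S} regardless of what the other three are.

\begin{corollary}\label{cor:weights}
Let $\ell$ be as in Theorem~\ref{thm:general}, and let $\Omega$ and $Y$ be as in Theorem~\ref{thm:U3}. For any finitely supported $f_1,f_2,f_3\colon\Z\to\C$,
\begin{equation}
\sum_{x\in\Z^2}\Omega\Big(\frac{\ell_4(x)}X\Big)(\cL-\cL_Y)(\ell_4(x))\prod_{i=1}^3f_i(\ell_i(x))
\ll X^{\frac12+\epsilon}\,Y^{-\frac1{40}}\prod_{i=1}^3\|f_i\|_2 .
\end{equation}
\end{corollary}

\begin{proof}
Insert \eqref{e:U3} into Lemma~\ref{lem:gvn} below.
\end{proof}

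If one of the four forms is the common difference itself, we obtain a result in which only a single variable is summed.

\begin{corollary}\label{cor:triple}
Fix $W\in C_c^\infty(0,\infty)$. Let $\cM_h(X)$ denote \eqref{e:M} for the system $(d,d+h,d+2h)$ in the one variable $d$. Then
\begin{equation}\label{e:triple}
\sum_{1\leq h\leq X}\Big|\sum_dW(d/X)\cL(d)\cL(d+h)\cL(d+2h)-\cM_h(X)\Big|^2\ll X^{3-\frac1{2800}+\epsilon}.
\end{equation}
\end{corollary}

\begin{proof}
Take $Y=X^{1/140}$. Let $R(h)$ be the change in the sum over $d$ when all three factors $\cL$ are replaced by $\cL_Y$. On the support of the sum, $d+h$ and $d+2h$ are $\asymp X$, so we may attach smooth cutoffs to these arguments at no cost. Make the three replacements one at a time, and apply Corollary~\ref{cor:weights} to the forms $h$, $d$, $d+h$, $d+2h$, using the $\ell^2$ bounds in Theorem~\ref{thm:U3}. For every $f$ supported in $[1,X]$ this gives
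\[
\sum_hf(h)R(h)\ll X^{\frac32+\epsilon}Y^{-\frac1{40}}\|f\|_2 .
\]
By duality $\sum_{h\le X}|R(h)|^2\ll X^{3+\epsilon}Y^{-1/20}$. By Proposition~\ref{prop:main}, the sum formed with $\cL_Y$ is $\cM_h(X)+O(X^{1+\epsilon}Y^{-1/8})$ for each $h$, and \eqref{e:triple} follows.
\end{proof}

We know of no earlier asymptotic formula for $S_\ell(X)$ with four binary forms, even without a power saving. Our method does not reach five binary forms. Nor does it evaluate the triple correlation for any individual $h$.

When all the discriminants coincide, the first two moments were found by Jutila \cite{Jut81}, and the third by Soundararajan \cite{Sou00}; see also Diaconu, Goldfeld and Hoffstein \cite{DGH03}. Heath-Brown \cite{HB95} bounded the fourth moment to within $X^\epsilon$, and we use his bound. Shen and Stucky \cite{SS24} gave an asymptotic formula for it which saves a power of $\log X$.

By the work of Goldfeld and Hoffstein \cite{GH85}, the numbers $L(1/2,\chi_d)$ are Fourier coefficients of an Eisenstein series of half-integral weight. The closest earlier results concern the analogous question in integral weight. Heath-Brown \cite{HB03} treated sums of two squares along four binary linear forms, saving a power of the logarithm, and de la Bret\`eche and Browning \cite{BB08} refined this. Matthiesen \cite{Mat12} found the leading term for the divisor function along any system of finite complexity. For triple correlations of divisor functions averaged over the shift, see Blomer \cite{Blo17}. The arguments for four or more forms start from the convolution structure of these multiplicative functions, whereas $\cL(d)$ is not multiplicative in $d$.

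The plan of subtracting a model and bounding the remainder in a Gowers norm is that of Green and Tao \cite{GT10}; compare also \cite{MSTT23}. The cancellation that we need at the largest moduli comes from bilinear forms with Kloosterman fractions. These were first estimated by Duke, Friedlander and Iwaniec \cite{DFI97}. We use the version of Bettin and Chandee \cite{BC18}, and refer to Pascadi \cite{Pas26} for more recent work on such sums.

\subsection{An outline of the paper}
In \S\ref{s:model} we write $\cL-\cL_Y$ as a combination of Dirichlet polynomials of lengths $M$ between $Y$ and $X^{1/2+\epsilon}$. For such a polynomial $F$, the quantity $\|F\|_{U^3}^8$ is the fourth moment, over $k$ and $\theta$, of the shifted convolution sum
\[
C(k,\theta)=\sum_dF(d+k)\overline{F(d)}e(d\theta).
\]

In \S\ref{s:shifted} we prove two bounds for $C(k,\theta)$. The first is uniform in $\theta$, but it becomes trivial at $M=X^{1/2}$. The second saves a power at $M=X^{1/2}$, but only for $\theta$ very near $0$.

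In \S\ref{s:gowers} we show that this is enough. The function $\theta\mapsto\sum_k|C(k,\theta)|^4$ is positive definite, so its mean over the circle is at most a weighted mean over a short arc about $0$.

The moments of $\cL_Y$ are computed in \S\ref{s:main}, and the theorems are proved in \S\ref{s:proofs}.

\section{Construction of the model from the functional equation}\label{s:model}

\subsection{The formula for $\cL(d)$}
Let $d$ be odd and square-free. The function $(8d/\pi)^{u/2}\Gamma(u/2)L(u,\chi_{8d})$ is entire and invariant under $u\mapsto1-u$. As in \cite[\S2]{Sou00}, a contour shift gives
\[
L(1/2,\chi_{8d})=\frac2{2\pi i}\int_{(1)}\Big(\frac{8d}\pi\Big)^{z/2}\frac{\Gamma(\frac14+\frac z2)}{\Gamma(\frac14)}L(1/2+z,\chi_{8d})\,\frac{dz}z .
\]
For any odd $d>0$ and $\Re(z)>\frac12$, put
\begin{equation}
D(z;d)=\sumflat_m\jac{8d}mm^{-\frac12-z}.
\end{equation}
For square-free $d$ the Euler products show that $L(1/2+z,\chi_{8d})=D(z;d)\prod_{p\nmid 2d}(1-p^{-1-2z})^{-1}$. Since $\rho_z(d)$ vanishes unless $d$ is odd and square-free, we have for all $d\geq1$
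\begin{equation}
\cL(d)=\frac1{2\pi i}\int_{(1)}K(z)\,d^{z/2}\rho_z(d)\,D(z;d)\,dz .
\end{equation}

Let $V(x)=V_0(x)-V_0(2x)$, which is supported in $[\frac12,2]$ and bounded by $1$. Put
\begin{equation}
D_M(z;d)=\sumflat_m\jac{8d}m\frac{V(m/M)}{m^{\frac12+z}} .
\end{equation}
We have $1-V_0(m/Y)=\sum_MV(m/M)$, where $M$ runs over $2Y,4Y,8Y,\dots$. Suppose that $d\ll X$. For $M>X^{1/2+\epsilon}$ we move the line of integration to $\Re(z)=A$, with $A$ large. There $d^{z/2}D_M(z;d)\ll_AM^{1/2}(X^{1/2}/M)^A$, so these terms are negligible. For the other $M$ we move it to $\Re(z)=\epsilon$. Thus
\begin{equation}\label{e:difference}
\cL(d)-\cL_Y(d)=\sum_{\substack{M=2^jY,\ j\geq1\\ M\leq X^{1/2+\epsilon}}}\frac1{2\pi i}\int_{(\epsilon)}K(z)\,d^{z/2}\rho_z(d)\,D_M(z;d)\,dz+O(X^{-10}).
\end{equation}

\subsection{The fourth moment of $D_M(z;d)$}
By \cite[Theorem~2]{HB95}, for fixed $\frac12\leq\sigma<1$, $Q\geq1$ and $y\in\R$,
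\begin{equation}\label{e:HB}
\sumflat_{d\leq Q}|L(\sigma+iy,\chi_{8d})|^4\ll\big(Q(1+|y|)\big)^{1+\epsilon}.
\end{equation}
We need a version in which $d$ is not required to be square-free.

\begin{lemma}\label{lem:fourth}
For $\Re(z)=\epsilon$ and $M\geq1$,
\[
\sum_{d\ll X,\ 2\nmid d}|D_M(z;d)|^4\ll X^{1+\epsilon}(1+|z|)^2 .
\]
\end{lemma}

\begin{proof}
Write $d=a^2d_0$ with $d_0$ odd and square-free. Then
\[
D(z;d)=\frac{L(1/2+z,\chi_{8d_0})}{\zeta(1+2z)}\prod_{p\mid a}\big(1-\chi_{8d_0}(p)p^{-\frac12-z}\big)\prod_{p\mid2d}\big(1-p^{-1-2z}\big)^{-1}.
\]
As $\chi_{8d_0}$ is non-principal, this is holomorphic in $\Re(z)>0$. For $\Re(z)\geq\epsilon$ it is $\ll d^\epsilon|L(1/2+z,\chi_{8d_0})|$. Let $\widetilde V$ be the Mellin transform of $V$. Mellin inversion and a contour shift give
\[
D_M(z;d)=\frac1{2\pi}\int_\R\widetilde V(iy)M^{iy}D(z+iy;d)\,dy .
\]
The function $\widetilde V(iy)$ decays rapidly. Apply H\"older's inequality in $y$, then \eqref{e:HB} with $Q\ll X/a^2$, and sum over $a$.
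\end{proof}

\section{Analysis of the shifted convolution sum $C(k,\theta)$}\label{s:shifted}

In this section and the next, $\Omega\in C_c^\infty(0,\infty)$, $1\leq M\leq X^{1/2+\epsilon}$, and
\begin{equation}\label{e:F}
F(d)=\one_{2\nmid d}\;\Omega(d/X)\sum_m\frac{\alpha_m}{\sqrt m}\jac dm .
\end{equation}
The coefficients satisfy $|\alpha_m|\leq1$ and are supported on odd square-free $m\in[M/2,2M]$. They are otherwise arbitrary. Once the support of $\Omega$ is fixed, the implied constants grow at most polynomially with the size of finitely many derivatives of $\Omega$. Put
\begin{equation}\label{e:C}
C(k,\theta)=\sum_dF(d+k)\overline{F(d)}\,e(d\theta).
\end{equation}
This section is devoted to the proof of the following bounds.

\begin{proposition}\label{prop:shifted}
Let $k\neq0$. For all real $\theta$,
\begin{equation}\label{e:C1}
C(k,\theta)\ll X^\epsilon\big(XM^{-\frac12}+M^2\big).
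\end{equation}
If $1\leq H\leq X^{1/100}$ and $|\theta|\leq H/X$, then
\begin{equation}\label{e:C2}
C(k,\theta)\ll X^\epsilon\big(XM^{-1}+H^3M^{\frac{39}{20}}\big).
\end{equation}
\end{proposition}

The sum vanishes unless $k$ is even and $k\ll X$. We therefore write $k=2h$, with $0<|h|\ll X$.

\subsection{The dual description of $C(k,\theta)$}
Let $w(x)=\Omega(x+k/X)\overline{\Omega(x)}$. Then $\widehat w$ and its derivative decay rapidly, uniformly in $k$. For odd $n$ let $\varepsilon_n=1$ if $n\equiv1\pmod 4$ and $\varepsilon_n=i$ otherwise. For odd square-free $g$ let
\begin{equation}
T_g(v)=\sum_{u\bmod g}\jac{u(u+h)}ge\Big(\frac{uv}g\Big).
\end{equation}
If $p\nmid h$, then $T_p(0)=-1$, and $|T_p(v)|\leq2\sqrt p$ by Weil's bound. If $p\mid h$ we use the trivial bound $p$. By the Chinese remainder theorem,
\begin{equation}\label{e:T}
T_g(v)\ll g^{\frac12+\epsilon}(g,h)^{\frac12},\qquad |T_g(0)|\leq(g,h),\qquad |T_g(v)|\le g.
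\end{equation}

\begin{lemma}\label{lem:dual}
We have
\begin{multline}\label{e:dual}
C(2h,\theta)=\frac X2\sum_g\sum_{(m_1,n_1)=1}\frac{\alpha_{gm_1}\overline{\alpha_{gn_1}}}{g^2m_1n_1}\,\varepsilon_{m_1n_1}\sum_{j\in\Z}(-1)^j\jac{2gj}{m_1n_1}T_g(j\,\overline{m_1n_1})\\
\times e\Big(-\frac{jh\,\overline{gn_1}}{m_1}\Big)\,\widehat w\Big(\frac{Xj}{2gm_1n_1}-X\theta\Big).
\end{multline}
Here $\overline{m_1n_1}$ is an inverse modulo $g$, and $\overline{gn_1}$ is an inverse modulo $m_1$.
\end{lemma}

\begin{proof}
Open $F(d+k)$ and $\overline{F(d)}$, with variables $m$ and $n$. Write $g=(m,n)$, $m=gm_1$, $n=gn_1$ and $q=gm_1n_1$. The numbers $g,m_1,n_1$ are odd and pairwise coprime. The odd classes modulo $2q$ are $q+2u$, with $u$ running modulo $q$. Poisson summation modulo $2q$ therefore gives
\[
\sum_{2\nmid d}\jac{d+2h}m\jac dnw\Big(\frac dX\Big)e(d\theta)=\frac X{2q}\jac2{m_1n_1}\sum_j(-1)^jG_j\,\widehat w\Big(\frac{Xj}{2q}-X\theta\Big),
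\]
where $G_j=\sum_{u\bmod q}\jac{u+h}m\jac une(ju/q)$. This is a product of sums modulo $m_1$, $n_1$ and $g$. The first two are Gauss sums of primitive characters, and the three factors are
\[
e\Big(-\frac{jh\,\overline{gn_1}}{m_1}\Big)\jac{jgn_1}{m_1}\varepsilon_{m_1}\sqrt{m_1},\qquad \jac{jgm_1}{n_1}\varepsilon_{n_1}\sqrt{n_1},\qquad T_g(j\,\overline{m_1n_1}).
\]
Quadratic reciprocity gives $\jac{n_1}{m_1}\jac{m_1}{n_1}\varepsilon_{m_1}\varepsilon_{n_1}=\varepsilon_{m_1n_1}$. Multiply by $\alpha_m\overline{\alpha_n}/\sqrt{mn}$ and sum over $m$ and $n$.
\end{proof}

In \eqref{e:dual} we always have $M^2/4\leq g^2m_1n_1\leq4M^2$. Because of the Jacobi symbol, only terms with $(j,m_1n_1)=1$ contribute.

\subsection{An upper bound for general $\theta$}
Fix $g$. The fractions $j/(m_1n_1)$ that contribute are in lowest terms, with denominator at most $4M^2/g^2$. Distinct ones are thus $\gg g^4/M^4$ apart, and each arises from $O(X^\epsilon)$ triples $(j,m_1,n_1)$. The argument of $\widehat w$ is $\frac X{2g}\big(\frac j{m_1n_1}-2g\theta\big)$. Hence the sum of $|\widehat w|$ over these triples is $\ll X^\epsilon\big(1+M^4/(g^3X)\big)$. By \eqref{e:T},
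\[
C(2h,\theta)\ll\frac{X^{1+\epsilon}}{M^2}\sum_{g\leq2M}g^{\frac12}(g,h)^{\frac12}\Big(1+\frac{M^4}{g^3X}\Big)\ll X^\epsilon\big(XM^{-\frac12}+M^2\big).
\]
In the last step we used $\sum_{g\leq2M}(g,h)\ll MX^\epsilon$, which holds since $0<|h|\ll X$. This proves \eqref{e:C1}.

\subsection{An upper bound for small $\theta$}
We use the following case of \cite[Theorem~1]{BC18}. Let $a_u$ and $b_v$ be complex numbers supported on positive integers $u\asymp A$ and $v\asymp B$, and let $\vartheta$ be a non-zero integer. Then
\begin{equation}\label{e:BC}
\sum_{(u,v)=1}a_ub_v\,e\Big(\frac{\vartheta\bar v}u\Big)\ll\|a\|_2\|b\|_2\Big(1+\frac{|\vartheta|}{AB}\Big)^{\frac12}(AB)^{\frac7{20}+\epsilon}(A+B)^{\frac14}.
\end{equation}
To obtain this, give the third variable in that theorem the single value $1$. The second term of the bound there, $(AB)^{3/8+\epsilon}(A+B)^{1/8}$, may be dropped because $AB\leq(A+B)^2$.

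Now suppose that $|\theta|\leq H/X$. If $j=0$ in \eqref{e:dual}, then $m_1=n_1=1$. By \eqref{e:T} these terms contribute
\[
\ll\frac X{M^2}\sum_{g\leq2M}(g,h)\ll\frac{X^{1+\epsilon}}M .
\]
By the rapid decay of $\widehat w$, the other terms may be restricted, with a negligible error, to
\begin{equation}\label{e:jrange}
0<|j|\leq\frac{HM^2}{gX^{1-\epsilon}} .
\end{equation}
As $M\leq X^{1/2+\epsilon}$, this forces $g\ll HX^\epsilon$. Fix $g$ and $j$. We separate the variables $m_1$ and $n_1$ in two steps.

First put $y=g^2m_1n_1/M^2\in[\frac14,4]$. The smooth part of the summand is $M^{-2}\Phi(y)$, where
\[
\Phi(y)=\frac1y\,\widehat w\Big(\frac{Xjg}{2M^2y}-X\theta\Big).
\]
By \eqref{e:jrange}, $\Phi$ and $\Phi'$ are $\ll HX^\epsilon$ on $[\frac18,8]$. Multiply $\Phi$ by a smooth cutoff supported in that interval and equal to $1$ on $[\frac14,4]$, and apply Mellin inversion. This gives $\Phi(y)=\int_\R\varphi(\tau)y^{i\tau}d\tau$ on $[\frac14,4]$. By Cauchy--Schwarz and Plancherel, $\int|\varphi|\ll HX^\epsilon$.

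Second, split $m_1$ into residue classes modulo $4g$. Within one class, $\varepsilon_{m_1n_1}T_g(j\,\overline{m_1n_1})$ depends on $n_1$ alone.

For each $\tau$ and each class we now have a sum of the shape \eqref{e:BC}, with
\[
u=m_1\asymp M/g,\qquad v=gn_1\asymp M,\qquad\vartheta=-jh,\qquad|a_u|\leq1,\qquad|b_v|\leq g .
\]
The condition $(m_1,n_1)=1$ is the same as $(u,v)=1$, since $\alpha_{gm_1}=0$ unless $(g,m_1)=1$. The sequence $b$ has $O(M/g)$ non-zero terms, so $\|b\|_2\ll(gM)^{1/2}$. By Cauchy--Schwarz, the norms $\|a\|_2$ for the $4g$ classes have sum $\ll g^{1/2}(M/g)^{1/2}=M^{1/2}$. Finally $|\vartheta|/(AB)\ll|jh|g/M^2\ll HX^\epsilon$, by \eqref{e:jrange}. The contribution of the pair $(g,j)$ to \eqref{e:dual} is therefore
\[
\ll X^\epsilon\cdot\frac X{M^2}\cdot H\cdot g^{\frac12}M\cdot H^{\frac12}\Big(\frac{M^2}g\Big)^{\frac7{20}}M^{\frac14}
=\frac{X^{1+\epsilon}}{M^2}H^{\frac32}g^{\frac3{20}}M^{\frac{39}{20}} .
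\]
Summing over $j$ in \eqref{e:jrange}, and then over $g$, we get
\[
X^\epsilon H^{\frac52}M^{\frac{39}{20}}\sum_{g\ll HX^\epsilon}g^{-\frac{17}{20}}\ll X^\epsilon H^3M^{\frac{39}{20}} .
\]
This proves \eqref{e:C2}, and with it Proposition~\ref{prop:shifted}. \qed

\section{Analysis of the Gowers norm}\label{s:gowers}

We now convert Proposition~\ref{prop:shifted} into a bound for the $U^3$ norm.

\begin{proposition}\label{prop:gowers}
Let $F$ be as in \eqref{e:F}, and let $N\geq1$ satisfy $\|F\|_4^4\leq NX$. Then
\begin{equation}
\|F\|_{U^3}^8\ll N^2X^{4+\epsilon}\big(M^{-1}+X^{-\frac1{140}}\big).
\end{equation}
\end{proposition}

\subsection{Two general inequalities}
In this subsection $F$ is any finitely supported function on $\Z$. We define $C(k,\theta)$ by \eqref{e:C} and put $\phi(\xi)=\sum_dF(d)e(d\xi)$. From \eqref{e:gowers}, Parseval's identity and Cauchy--Schwarz respectively,
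\begin{equation}\label{e:basic}
\|F\|_{U^3}^8=\sum_k\int_0^1|C(k,\theta)|^4d\theta,\qquad\sum_k\int_0^1|C(k,\theta)|^2d\theta=\|F\|_2^4,\qquad|C(k,\theta)|\leq\|F\|_2^2 .
\end{equation}
Together these give
\begin{equation}\label{e:U3L2}
\|F\|_{U^3}\leq\|F\|_2 .
\end{equation}
Also $C(k,\theta)$ is the $k$th Fourier coefficient of $\xi\mapsto\phi(\xi)\overline{\phi(\xi-\theta)}$. So for each $\theta$,
\begin{equation}\label{e:parseval}
\sum_k|C(k,\theta)|^2=\int_0^1|\phi(\xi)\phi(\xi-\theta)|^2d\xi\leq\|F\|_{U^2}^4 .
\end{equation}

The first lemma restricts $\theta$ to a short arc. It rests on the invariance of the $U^3$ norm under the Fourier transform. That invariance and \eqref{e:U3L2} can be found in Eisner and Tao \cite{ET12}.

\begin{lemma}\label{lem:local}
For $0<\eta\leq\frac12$,
\[
\|F\|_{U^3}^8\leq\frac1\eta\int_{-\eta}^\eta\sum_k|C(k,\theta)|^4\,d\theta .
\]
\end{lemma}

\begin{proof}
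Let $\Psi(\theta)=\sum_k|C(k,\theta)|^4$. A trigonometric polynomial $G$ with Fourier coefficients $c_k$ satisfies
\[
\sum_k|c_k|^4=\int_{[0,1]^3}G(\xi)\overline{G(\xi+a)}\,\overline{G(\xi+b)}G(\xi+a+b)\,d\xi\,da\,db .
\]
Apply this to $G(\xi)=\phi(\xi)\overline{\phi(\xi-\theta)}$, and regroup the eight factors. With
\[
\phi_{a,b}(\xi)=\phi(\xi)\overline{\phi(\xi+a)}\,\overline{\phi(\xi+b)}\phi(\xi+a+b)
\]
we obtain
\[
\Psi(\theta)=\int_{[0,1]^2}\int_0^1\phi_{a,b}(\xi)\overline{\phi_{a,b}(\xi-\theta)}\,d\xi\,da\,db .
\]
The inner integral is an autocorrelation, so all the Fourier coefficients of $\Psi$ are non-negative. The same is true of the kernel $\kappa(\theta)=\eta^{-1}\max(0,1-|\theta|/\eta)$ on $[-\frac12,\frac12]$, whose mean is $1$. By Parseval, $\int\Psi\leq\int\Psi\kappa$. The lemma follows from \eqref{e:basic}, since $\Psi\geq0$ and $\kappa\leq1/\eta$.
\end{proof}

The second lemma is a generalized von Neumann inequality, as in \cite{Gow01,GT10}. Our functions are unbounded, so we prove a version that involves only $\ell^2$ norms.

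\begin{lemma}\label{lem:gvn}
Let $\ell_1,\dots,\ell_4\in\Z[x_1,x_2]$ be pairwise non-proportional linear forms. For finitely supported $f_1,\dots,f_4\colon\Z\to\C$,
\[
\Big|\sum_{x\in\Z^2}\prod_{i=1}^4f_i(\ell_i(x))\Big|\leq\|f_1\|_2\|f_2\|_2\|f_3\|_2\|f_4\|_{U^3}.
\]
\end{lemma}

\begin{proof}
Let $v_1$ and $v_2$ generate the kernels of $\ell_1$ and $\ell_2$ in $\Z^2$. The integers $a_i=\ell_i(v_1)$ for $i\neq1$, and $b_i=\ell_i(v_2)$ for $i\neq2$, are non-zero.

We begin with three functions $g_2,g_3,g_4$. By Cauchy--Schwarz over the values of $\ell_2$,
\[
\Big|\sum_x\prod_{i=2}^4g_i(\ell_i(x))\Big|^2\leq\|g_2\|_2^2\sum_k\sum_x\Delta_{b_3k}g_3(\ell_3(x))\,\Delta_{b_4k}g_4(\ell_4(x)).
\]
The map $(\ell_3,\ell_4)$ is a bijection from $\Z^2$ onto a sublattice of finite index. The indicator function of this sublattice is an average of characters $e(\xi_3n_3+\xi_4n_4)$. For each character the sum over $(n_3,n_4)$ factors. Cauchy--Schwarz in $k$ and \eqref{e:parseval} then give
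\begin{equation}\label{e:three}
\Big|\sum_x\prod_{i=2}^4g_i(\ell_i(x))\Big|\leq\|g_2\|_2\|g_3\|_{U^2}\|g_4\|_{U^2}.
\end{equation}

Now let $\Lambda$ be the sum in the lemma. Use Cauchy--Schwarz over the values of $\ell_1$, then \eqref{e:three}, and then H\"older's inequality with exponents $2,4,4$:
\[
|\Lambda|^2\leq\|f_1\|_2^2\sum_k\|\Delta_{a_2k}f_2\|_2\|\Delta_{a_3k}f_3\|_{U^2}\|\Delta_{a_4k}f_4\|_{U^2}\leq\|f_1\|_2^2\|f_2\|_2^2\|f_3\|_{U^3}^2\|f_4\|_{U^3}^2 .
\]
Finally apply \eqref{e:U3L2} to $f_3$.
\end{proof}

\subsection{Upper bounds for $\|F\|_{U^3}$}
We return to the function \eqref{e:F} and prove Proposition~\ref{prop:gowers}. By Cauchy--Schwarz, $\|F\|_2^4\ll NX^2$. For the term $k=0$, Parseval's identity gives
\begin{equation}\label{e:k0}
\int_0^1|C(0,\theta)|^4d\theta\leq\|F\|_2^4\int_0^1|C(0,\theta)|^2d\theta=\|F\|_2^4\|F\|_4^4\ll N^2X^3 .
\end{equation}

Suppose first that $M\leq X^{1/3}$. Then \eqref{e:C1} gives $|C(k,\theta)|^2\ll X^{2+\epsilon}/M$ for $k\neq0$. By \eqref{e:basic} and \eqref{e:k0},
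\[
\|F\|_{U^3}^8\ll N^2X^3+\frac{X^{2+\epsilon}}M\|F\|_2^4\ll\frac{N^2X^{4+\epsilon}}M .
\]

Now suppose that $X^{1/3}<M\leq X^{1/2+\epsilon}$. We need a bound for $\phi(\xi)=\sum_dF(d)e(d\xi)$. Insert
\[
\one_{2\nmid d}=\frac{1-e(d/2)}2,\qquad\jac dm=\frac1{\varepsilon_m\sqrt m}\sum_{a\bmod m}\jac ame\Big(\frac{ad}m\Big)
\]
into \eqref{e:F}, and apply Poisson summation in $d$. The reduced fractions $a/m$ are $\gg M^{-2}$ apart. Writing $\|\cdot\|$ for the distance to the nearest integer, we get
\[
|\phi(\xi)|\ll\frac XM\,\sup_{\xi'}\sum_{m\leq2M}\ \sum_{\substack{a\bmod m\\(a,m)=1}}\Big(1+X\Big\|\xi'+\frac am\Big\|\Big)^{-2}\ll\frac XM\Big(1+\frac{M^2}X\Big)\ll\frac{X^{1+\epsilon}}M .
\]
Hence $\|F\|_{U^2}^4\leq\sup|\phi|^2\,\|F\|_2^2\ll NX^{3+\epsilon}/M^2$. For $|\theta|\leq H/X$, this bound together with \eqref{e:C2} and \eqref{e:parseval} yields
\[
\sum_{k\neq0}|C(k,\theta)|^4\ll\Big(\frac{X^2}{M^2}+H^6M^{\frac{39}{10}}\Big)\frac{NX^{3+\epsilon}}{M^2}\ll NX^{4+\epsilon}\big(X^{-\frac13}+H^6X^{-\frac1{20}}\big).
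\]
Apply Lemma~\ref{lem:local} with $\eta=H/X$, and use \eqref{e:k0} for the term $k=0$. This gives
\[
\|F\|_{U^3}^8\ll N^2X^{4+\epsilon}\big(H^{-1}+X^{-\frac13}+H^6X^{-\frac1{20}}\big).
\]
The proposition follows on taking $H=X^{1/140}$. \qed

\section{Analysis of the main term}\label{s:main}

We treat two systems at once:
\begin{enumerate}
\item[(a)] $s=2$, $t=4$, and $\psi=\ell$, with $\ell$ and $W$ as in Theorem~\ref{thm:general};
\item[(b)] $s=1$, $t=3$, and $\psi=(x,x+h,x+2h)$, with $1\leq h\leq X$ and $W\in C_c^\infty(0,\infty)$.
\end{enumerate}
In both cases $\psi_i(x)\asymp X$ on the support of $W(x/X)$. Let $\mathfrak d$ be the product of the six determinants $\det(\ell_i,\ell_j)$, $i<j$, in case (a), and let $\mathfrak d=h$ in case (b). We prove the following evaluation.

\begin{proposition}\label{prop:main}
For $1\leq Y\leq X^{1/140}$, and uniformly in $h$ in case (b),
\begin{equation}\label{e:mainprop}
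\sum_{x\in\Z^s}W(x/X)\prod_{i=1}^t\cL_Y(\psi_i(x))=\cM_\psi(X)+O\big(X^{s+\epsilon}Y^{-\frac18}\big).
\end{equation}
\end{proposition}

\subsection{Factorization of $Z_\psi(\bz)$}\label{ss:euler}
For a subset $J\subseteq\{1,\dots,t\}$, and for a tuple $\bm=(m_1,\dots,m_t)$ of odd square-free positive integers, put
\[
c_p(J;\bz)=\E_{x\in(\Z/p^2\Z)^s}\ \prod_{i=1}^t\rho_{z_i,p}(\psi_i(x))\prod_{i\in J}\jac{8\psi_i(x)}p,\qquad
c(\bm;\bz)=\prod_pc_p(\{i:p\mid m_i\};\bz).
\]
Suppose that $\Re(z_i)\geq-\frac18$ for all $i$. If $p\nmid2\mathfrak d$, then each $\psi_i(x)$ is equidistributed modulo $p^2$, and \eqref{e:rho} gives
\[
c_p(J;\bz)=\E_{x\in(\Z/p\Z)^s}\ \prod_{i\in J}\jac{8\psi_i(x)}p+O(p^{-\frac74}).
\]
The average on the right is $1$ if $J$ is empty, and $0$ if $|J|=1$. If $|J|=2$ it is $0$ in case (a) and $-1/p$ in case (b). For $|J|\geq3$ we bound it by $1$. Thus
\[
\sum_J|c_p(J;\bz)|\,p^{-\frac38|J|}=1+O(p^{-\frac98}).
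\]
For $p\mid2\mathfrak d$ the left side is $O(1)$, and $0<|\mathfrak d|\ll X$. Consequently
\begin{equation}\label{e:absolute}
\sumflat_{m_1,\dots,m_t}\frac{|c(\bm;\bz)|}{(m_1\cdots m_t)^{3/8}}\ll X^\epsilon\qquad\text{for }\Re(z_i)\geq-\tfrac18 .
\end{equation}
Expanding the product \eqref{e:Z}, we have in the same region
\begin{equation}\label{e:Zseries}
Z_\psi(\bz)=\sumflat_{m_1,\dots,m_t}c(\bm;\bz)\prod_{i=1}^tm_i^{-\frac12-z_i}.
\end{equation}
The product converges absolutely and uniformly there. So $Z_\psi(\bz)$ is continuous and $O(X^\epsilon)$ on this region, and holomorphic in its interior.

\subsection{The moments of $\cL_Y$}
Insert \eqref{e:model} into the left side of \eqref{e:mainprop}, with all lines of integration at $\Re(z_i)=\epsilon$. Since $K$ decays exponentially, we may assume that $|z_i|\leq X^\epsilon$ when estimating errors. For fixed $\bz$ and $m_i\leq2Y$ we must evaluate
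\[
\Sigma=\sum_xW(x/X)\prod_{i=1}^t\psi_i(x)^{z_i/2}\rho_{z_i}(\psi_i(x))\jac{8\psi_i(x)}{m_i}.
\]

Write $\rho_z(d)=\one_{2\nmid d}\sum_{r\mid d}\nu_z(r)$. Here $\nu_z$ is the multiplicative function supported on odd cube-free integers with
\[
\nu_z(p)=-p^{-1-2z},\qquad\nu_z(p^2)=-1+p^{-1-2z}.
\]
Then $\nu_z(r)\ll r^\epsilon$, and $\sum_r|\nu_z(r)|r^{-1/2-\epsilon}\ll1$. Let $R=Y^5$, and restrict each of the $t$ divisor sums to $r_i\leq R$. There are $O(X^s/r)$ points $x$ in the support with $r\mid\psi_i(x)$. So the restriction changes $\Sigma$ by
\[
\ll X^{s+\epsilon}\max_i\sum_{r>R}\frac{|\nu_{z_i}(r)|}r\ll X^{s+\epsilon}R^{-\frac12}.
\]

For fixed $r_1,\dots,r_t\leq R$, the arithmetic part of the summand is periodic in $x$. Its period divides $2\prod r_im_i\ll(RY)^4\leq X^{1/5}$. By Poisson summation, the sum over $x$ equals $I_\psi(\bz)$ times the mean of this periodic function, with a negligible error.

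Next we remove the restriction $r_i\leq R$ from the sum of these means. Each mean is bounded by the density $\delta(r_1,\dots,r_t)$ of the $x$ for which $r_i\mid\psi_i(x)$ for all $i$. For each index $i_0$,
\begin{equation}\label{e:rankin}
\sum_{r_1,\dots,r_t}r_{i_0}^{\frac12-\epsilon}\,\delta(r_1,\dots,r_t)\prod_i|\nu_{z_i}(r_i)|\ll1 .
\end{equation}
Indeed, the Euler factor at $p$ is the mean of a function of $x$. That function equals $1$ unless $p$ divides some $\psi_i(x)$, it is $1+O(p^{-1/2})$ unless $p^2$ divides some $\psi_i(x)$, and it is always $O(p^{1-2\epsilon})$. The Euler factor is therefore $1+O(p^{-1-2\epsilon})$. By \eqref{e:rankin}, the terms with some $r_i>R$ contribute $O(R^{-1/2+\epsilon})$. The complete sum of the means is $c(\bm;\bz)$, by the Chinese remainder theorem. We conclude that
\[
\Sigma=c(\bm;\bz)\,I_\psi(\bz)+O\big(X^{s+\epsilon}R^{-\frac12}\big).
\]

Now multiply by $\prod_im_i^{-1/2-z_i}V_0(m_i/Y)$ and sum over $\bm$. The errors total $O(X^{s+\epsilon}Y^2R^{-1/2})=O(X^{s+\epsilon}Y^{-1/2})$. By \eqref{e:absolute}, the factors $V_0(m_i/Y)$ can be removed from the main term at a cost of $O(X^{s+\epsilon}Y^{-1/8})$. In view of \eqref{e:Zseries}, the left side of \eqref{e:mainprop} is
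\[
\frac1{(2\pi i)^t}\int_{(\epsilon)}\cdots\int_{(\epsilon)}Z_\psi(\bz)I_\psi(\bz)\prod_{i=1}^tK(z_i)\,dz_1\cdots dz_t+O\big(X^{s+\epsilon}Y^{-\frac18}\big).
\]
Replace each line by the circle $|z_i|=\epsilon$ together with the line $\Re(z_i)=-\frac18$. The integral over the product of the $t$ circles is $\cM_\psi(X)$. In every other term at least one variable has real part $-\frac18$, so that $I_\psi(\bz)\ll X^{s-1/16+\epsilon}$. Since $X^{-1/16}\leq Y^{-1/8}$, Proposition~\ref{prop:main} follows. \qed

\section{Proof of theorems}\label{s:proofs}

\subsection{Proof of Theorem~\ref{thm:U3}}
The $\ell^2$ bound for $\Omega(\cdot/X)\cL$ follows from \eqref{e:HB}. On $\Re(z)=\epsilon$ we have $\rho_z(d)\ll1$. So \eqref{e:difference} and Lemma~\ref{lem:fourth} give the same bound for $\Omega(\cdot/X)(\cL-\cL_Y)$, and hence for $\Omega(\cdot/X)\cL_Y$.

For \eqref{e:U3}, fix one of the $O(\log X)$ values of $M$ in \eqref{e:difference}, and fix $z$ with $\Re(z)=\epsilon$. Put
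\[
F(d)=\one_{2\nmid d}\,\Omega(d/X)\,(d/X)^{z/2}D_M(z;d).
\]
This is of the form \eqref{e:F}, with weight $\Omega(x)x^{z/2}$ and with $\alpha_m=\jac2mm^{-z}V(m/M)$ for odd square-free $m$. In the following bounds we suppress fixed powers of $1+|z|$, which are absorbed by the decay of $K(z)$. By Lemma~\ref{lem:fourth}, $\|F\|_4^4\ll X^{1+\epsilon}$. Since $M\geq Y$ and $X^{1/140}\geq Y$, Proposition~\ref{prop:gowers} gives
\begin{equation}\label{e:FU3}
\|F\|_{U^3}\ll X^{\frac12+\epsilon}Y^{-\frac18}.
\end{equation}

It remains to multiply by $\rho_z$. The function $\one_{b\mid d}$ is an average of additive characters, so multiplication by it does not increase the $U^3$ norm. For $A\geq1$ write
\[
\mu^2(d)=\sum_{a\leq A}\mu(a)\one_{a^2\mid d}+\beta(d),\qquad\beta(d)=\sum_{a^2\mid d,\ a>A}\mu(a).
\]
On the range $d\ll X$, the function $\beta$ is $O(X^\epsilon)$ and is supported on $O(X/A)$ integers. By \eqref{e:U3L2} and H\"older's inequality,
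\[
\|\beta F\|_{U^3}\leq\|\beta F\|_2\ll X^\epsilon(X/A)^{\frac14}\|F\|_4\ll X^{\frac12+\epsilon}A^{-\frac14}.
\]
Combining this with \eqref{e:FU3}, and taking $A=Y^{1/10}$, we get
\[
\|\mu^2F\|_{U^3}\ll X^{\frac12+\epsilon}\big(AY^{-\frac18}+A^{-\frac14}\big)\ll X^{\frac12+\epsilon}Y^{-\frac1{40}} .
\]
For odd $d$ we have $\rho_z(d)=\mu^2(d)\sum_b\mu(b)b^{-1-2z}\one_{b\mid d}$, and $\sum_bb^{-1-2\epsilon}\ll1$. Hence $\|\rho_zF\|_{U^3}$ satisfies the same bound. Multiply by $|K(z)X^{z/2}|$, integrate over $z$, and sum over $M$. By \eqref{e:difference} and the triangle inequality, this proves \eqref{e:U3}. \qed

\subsection{Proof of Theorem~\ref{thm:general}}
Take $Y=X^{1/140}$. Choose $\Omega\in C_c^\infty(0,\infty)$ equal to $1$ on each of the sets $\ell_i(\operatorname{supp}W)$. We may then multiply each factor of $S_\ell(X)$ by $\Omega(\ell_i(x)/X)$. As $\ell_1$ and $\ell_2$ are linearly independent, Fourier inversion gives
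\[
W(x/X)=\iint_{\R^2}W^*(\xi_1,\xi_2)\,e\Big(\frac{\xi_1\ell_1(x)+\xi_2\ell_2(x)}X\Big)d\xi_1\,d\xi_2
\]
with a fixed Schwartz function $W^*$. The exponentials can be absorbed into the first two factors, and this changes neither their $\ell^2$ norms nor their $U^3$ norms.

Now replace $\cL$ by $\cL_Y$ in one factor at a time. The hypothesis of Lemma~\ref{lem:gvn} is symmetric in the four forms. By that lemma and Theorem~\ref{thm:U3}, each replacement costs
\[
\ll X^{\frac32+\epsilon}\cdot X^{\frac12+\epsilon}Y^{-\frac1{40}}=X^{2-\frac1{5600}+\epsilon}.
\]
The asymptotic formula then follows from Proposition~\ref{prop:main}.

Since the $\ell_i$ are homogeneous,
\[
I_\ell(\bz)=X^{2+(z_1+\dots+z_4)/2}\int_{\R^2}W(x)\prod_i\ell_i(x)^{z_i/2}\,dx .
\]
Each $K(z_i)$ has a double pole with leading term $1/(2z_i^2)$. So \eqref{e:M} is $X^2$ times a polynomial in $\log X$ of degree at most $4$, whose top term is $(\frac14\log X)^4Z_\ell(0)\iint W$.

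At $\bz=0$, the function averaged in the $p$th factor of \eqref{e:Z} is non-negative. For odd $p$ it is positive exactly when no $\ell_i(x)$ is divisible by $p^2$. For $p=2$ it is positive exactly when all the $\ell_i(x)$ are odd. As the product converges absolutely, this gives the criterion for $Z_\ell(0)>0$. \qed

\subsection{Proof of Theorem~\ref{thm:AP}}
Apply Theorem~\ref{thm:general} to $\ell=(d,\,d+h,\,d+2h,\,d+3h)$. All four forms take the value $1$ at $(d,h)=(1,0)$, so $c=2^{-8}Z_\ell(0)$ is positive. \qed

\end{document}
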